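\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ind}{\mathrm{ind}}\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\OO}{\mathbb O}
\newcommand{\sG}{\mathscr G}\newcommand{\sP}{\mathscr P}
\newcommand{\sQ}{\mathscr Q}\newcommand{\sN}{\mathscr N}
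\newcommand{\sU}{\mathscr U}\newcommand{\sZ}{\mathscr Z}
\newcommand{\cS}{\mathcal S}\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cR}{\mathcal R}
\newcommand{\aaa}{\mathsf a}\newcommand{\bb}{\mathsf b}
\newcommand{\hh}{\mathsf h}\newcommand{\ttau}{\widetilde\tau}

\title{The Dual Pair $G_2\times F_4$ ($p$-adic case)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We restrict the minimal representation of split $p$-adic $E_8$ to $G_2\times F_4$. Every irreducible representation of $G_2$ has a nonzero big theta lift of finite length, and Howe duality holds for all those that do not occur in the Rallis--Schiffmann correspondence.

The exclusion is sharp on the unitary dual: the lift of a nontrivial unitarizable representation is reducible exactly when it occurs in that correspondence. In particular, Howe duality fails for infinitely many supercuspidal representations.
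\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$. A composition algebra $C$ over $F$ of dimension $2$, $4$ or $8$ gives a dual pair $\Aut(C)\times F_4$ in a group of type $E_6$, $E_7$ or $E_8$. Karasiewicz and Savin \cite{KS} settled the first two cases. There the big theta lift of an irreducible representation of $\Aut(C)$ is nonzero and of finite length, it is irreducible in the tempered case, and its cosocle determines the representation. We treat the last case, where $C=\OO$ is the split octonion algebra and $\sG=\Aut(\OO)$ has type $G_2$.

Let $G=F_4(F)$ and let $\Pi$ be the minimal representation of $\mathcal G=E_8(F)$. For a smooth $\sG$-module $\pi$ put $\Theta[\pi]=(\Pi\otimes\pi)_{\sG}$. The big theta lift of $\tau\in\mathrm{Irr}(\sG)$ is $\Theta(\tau)=\Theta[\ttau]$, and $\theta(\tau)$ is its cosocle.

Let $V\subset\OO$ be the space of trace zero elements. The Schwartz space $\cS(V)$ is the Weil representation of $\mathrm O(V)\times\Mp_2$, and its restriction to $\sG\times\Mp_2$ is the correspondence of Rallis and Schiffmann \cite{RS89,GG06}. We say that $\tau$ is of \emph{RS type} if it is a subquotient of $\cS(V)$. Such representations are never generic. They are the constituents of one family of degenerate principal series and of the lifts of supercuspidal representations of $\Mp_2$. Our first theorem, proved in Section \ref{rest}, gives Howe duality away from them.

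\begin{theorem}\label{A}
Let $\tau,\tau'\in\mathrm{Irr}(\sG)$.
\begin{enumerate}
\item $\Theta(\tau)$ is nonzero and has finite length.
\item If $\tau$ is not of RS type, then $\theta(\tau)$ is irreducible.
\item If neither $\tau$ nor $\tau'$ is of RS type and $\theta(\tau)\cong\theta(\tau')$, then $\tau\cong\tau'$.
\end{enumerate}
\end{theorem}

The second theorem decides irreducibility of the big lift for all tempered representations, and indeed on the whole unitary dual except at the trivial representation. It combines Theorems \ref{unitary} and \ref{reducible} with Proposition \ref{bound}.

\begin{theorem}\label{B}
Let $\tau\in\mathrm{Irr}(\sG)$ be unitarizable and nontrivial. Then $\Theta(\tau)$ is unitarizable, of length at most $4$. It is irreducible if and only if $\tau$ is not of RS type.
\end{theorem}

So the tempered statement of \cite{KS} is false for $\dim C=8$. To be explicit, let the unipotent subgroup of $\Mp_2$ act on $\cS(V)$ by $\psi(t\,n(v))$, where $n$ is the norm. Let $\rho$ be a genuine supercuspidal representation of $\Mp_2$ with no Whittaker functional for $t\mapsto\psi(-t)$. Its theta lift to $\SO(V)$ restricts to an irreducible supercuspidal representation $\tau_\rho$ of $\sG$, and infinitely many representations arise in this way \cite{RS89,GG06}.

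\begin{theorem}\label{C}
$\Theta(\tau_\rho)$ is the direct sum of two inequivalent irreducible representations.
\end{theorem}

Arthur's conjectures suggest a reason, which we do not use. The Arthur $\SL_2$ expected for $\Theta(\tau_\rho)$ has type $C_3(a_1)$, and its centralizer in $F_4(\mathbb C)$ is disconnected. We do not determine $\theta(\tau)$ when $\tau$ is trivial, or non-unitarizable of RS type.

The pair $G_2\times F_4$ goes back to Magaard and Savin \cite{MS97}, who computed Jacquet modules and lifted tempered spherical representations. Savin and Woodbury \cite{SW15} matched the spherical Hecke operators, and Loke and Savin \cite{LS17,LS26} have studied the real pair. Howe duality is known for the smaller $p$-adic pairs containing $G_2$, by Gan--Savin \cite{GS23} and Baki\'c--Savin \cite{BS}. Related recent work includes \cite{HS,S26,Wa}. We know of no earlier result on the length of $\Theta(\tau)$ for supercuspidal $\tau$.

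From \cite{KS} we take the use of twisted Jacquet modules together with Weissman's Fourier--Jacobi functor \cite{W03}. The counting argument of \cite{KS} does not carry over, because $\sG$ is much smaller than $\SO(V)$. Two new ingredients replace it. The first is a twisted Jacquet module, carrying a second copy of $G_2$, which detects every submodule of $\Theta(\tau)$. The second is an involution of $V^4/\sG$ which commutes with the Weil representation and splits the lifts of RS type. We also use the integral of matrix coefficients familiar from Li's work \cite{Li89}.

Section \ref{notation} fixes notation. Sections \ref{JMI} and \ref{JMII} compute Jacquet modules for two parabolic subgroups of $G$. Section \ref{lift} treats unitarizable representations, Section \ref{RS} those of RS type, and Section \ref{rest} the others.

\section{Notation}\label{notation}

\subsection{Representations of $p$-adic groups}
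We write $\nu$ for the absolute value of $F$ and for $|\det|$ on $\GL_2$. We fix a uniformizer $\varpi$ and an additive character $\psi\ne1$, and put $\psi_c(t)=\psi(ct)$. Normalized parabolic induction is $i_P$, and $\ind$ is unnormalized compact induction. For a unipotent group $X$, let $\sigma(X)$ be the kernel of $\sigma\to\sigma_X$. A smooth module over a vector group is a sheaf on the dual group, whose stalks are the twisted Jacquet modules. A vector in a smooth $\SL_2$-module that is fixed by a root subgroup is fixed by $\SL_2$.

A cocharacter $\hh$ defines a parabolic subgroup whose radical is contracted by $\hh(\varpi)$. The \emph{exponents} of $\sigma$ along $\hh$ are the real numbers $e$ such that $\hh(\varpi)$ has an eigenvalue of absolute value $|\varpi|^e$ on the unnormalized Jacquet module. Suppose that $\sigma$ has finite length and all these exceed $e_0$. By Casselman's theorem, its matrix coefficients at $\hh(t)$ are then $O(|t|^{e_0+\varepsilon})$ for $|t|\le1$ and some $\varepsilon>0$.

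The proper Levi subgroups of $\sG$ are products of general linear groups. So are those Levi subgroups of $G$ that have type $A$ and semisimple rank at most $2$. Both Weyl groups contain $-1$, so Langlands quotients attached to these Levi subgroups are self-dual.

\subsection{The group $G_2$}
A subspace of $V$ is \emph{null} if all products in it vanish; its dimension is at most $2$. Let $\sP$ and $\sQ$ be the stabilizers of a null plane and a null line, with radicals $\sN$ and $\sU$. The Heisenberg group $\sN$ is the pointwise stabilizer of the plane, its center $\sZ$ is a long root subgroup, and its characters are binary cubic forms. Let $\sQ^1=\SL_2\ltimes\sU$ be the pointwise stabilizer of the line.

Let $\aaa$ and $\bb$ be the coroots of the highest root and the highest short root. Then $\aaa(t)$ acts on the plane by $t$ and $\bb(t)$ acts on the line by $t^2$. The modulus characters are $\delta_{\sP}(\aaa(t))=|t|^6$ and $\delta_{\sQ}(\bb(t))=|t|^{10}$.

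Every quaternion algebra $C$ embeds in $\OO$, uniquely up to $\sG$. Its pointwise stabilizer $C^1\cong\SL_1(C)$ acts simply transitively on the vectors of any given nonzero norm in $C^\perp$. We put $C^0=C\cap V$.

Call $\tau$ \emph{moderate} if its exponents along $\aaa$ are positive and its exponents along $\bb$ exceed $-2$. A nontrivial unitarizable $\tau$ is moderate, by the Howe--Moore theorem. So is any $\tau$ whose Langlands exponent $\lambda$ satisfies $\langle\lambda,\aaa\rangle<3$, since $\langle\lambda,\bb\rangle\le2\langle\lambda,\aaa\rangle$. The contragredient $\ttau$ is isomorphic to $\bar\tau$ if $\tau$ is tempered, and to $\tau$ otherwise. Hence being moderate and being of RS type both pass to $\ttau$.

\subsection{The Heisenberg parabolic}
We follow \cite[Section 2]{KS}. The exceptional Jordan algebra is $\cJ=\cJ_F\oplus J(V^3)$. Here $\cJ_F$ is the space of symmetric matrices, and $J(x_1,x_2,x_3)$ is the hermitian matrix with $x_1,x_2,x_3$ in positions $23$, $31$, $12$. The groups $G\subset\mathcal G$ share a relative root system of type $G_2$, with $\alpha$ long and $\beta$ short, and with root groups $U_\gamma\subset\cU_\gamma$. Let $P=MN$ and $\mathcal P=\mathcal M\cN$ be the Heisenberg parabolics with center $Z=U_{2\alpha+3\beta}$. Let $\hh$ be the coroot of $Z$. We have $M\cong\mathrm{GSp}(W_6)$, with Siegel Levi subgroup containing $\GL_3$.

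The characters of $\cN$ form the space
\[
\mathbb W=F\oplus\cJ\oplus\cJ\oplus F=\mathbb W_F\oplus\Hom(W_6,V).
\]
The coordinates $(a,b,c,d)$ are dual to $\cU_{\alpha+3\beta},\cU_{\alpha+2\beta},\cU_{\alpha+\beta},\cU_\alpha$. We write $\xi=(\xi_F,\mathbf x)$ and say that $\xi$ lies above $\xi_F$, its restriction to $N$. The image of $\mathbf x$ is spanned by the $V$-components of the entries of $b$ and $c$. For $u\in\cJ$, the elements $\mathbf n(u)\in\cU_\beta$ and $\bar{\mathbf n}(u)\in\cU_{-\beta}$ satisfy
\begin{align*}
\mathbf n(u)(0,b,0,0)&=(0,\,b,\,b\times u,\,\tr(b*u^\#)),\\
\bar{\mathbf n}(u)(0,b,c,0)&=(\tr(b*u)+\tr(c*u^\#),\,b+c\times u,\,c,\,0).
\end{align*}
Let $\Omega\subset\mathbb W$ be the set of rank one elements. They satisfy $b^\#=ac$, and those with $a=1$ are the points $(1,b,b^\#,\det b)$.

Let $q$ be the quartic form on $\mathbb W_F$. The group $\Sp_6$ is transitive on each nonzero level set of $q$, since the stabilizers are forms of $\SL_3$ \cite{I70} and so have trivial Galois cohomology. Call $\xi\in\Omega$ \emph{regular} if $q(\xi_F)\ne0$. Call a smooth $G$-module $\sigma$ \emph{thin} if $\sigma_{N,\Psi}=0$ whenever $q(\Psi)\ne0$.

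\section{Jacquet Modules I}\label{JMI}

We use the following description of $\Pi$; see \cite[Theorem 6.1]{MS97} and \cite{GS05}.

\begin{theorem}\label{MS}
The $\cN$-module $\Pi_{Z,\psi}$ is irreducible, and there is an exact sequence
\[
0\to\cS(\Omega)\to\Pi_Z\to\Pi_{\cN}\to0 .
\]
The group $\cN$ acts on $f(\xi)$ by the character $\xi$, and $m\in\mathcal M$ acts by $f\mapsto|\det m|^{10/56}f(m^{-1}\,\cdot\,)$, where $\det$ is taken on $\cN/Z$. Moreover $\Pi_{\cN}=\Pi_7|\det|^{6/56}\oplus|\det|^{10/56}$, where $\Pi_7$ is the minimal representation of adjoint $E_7$.
\end{theorem}

Thus each $\Phi\in\Pi$ has a value $\Phi(\xi)$ at each $\xi\in\Omega$. For a nontrivial character of a subgroup between $Z$ and $N$, the twisted Jacquet module of $\Pi$ is the Schwartz space of the set of $\xi\in\Omega$ extending that character.

\subsection{Fiber calculation}
Put $A=ZU_{\alpha+3\beta}U_{\alpha+2\beta}$. It is normal in the maximal parabolic $P_2\subset G$ whose Levi subgroup contains $U_{\pm\alpha}$. Fix an invertible isotropic $b_0\in\cJ_F$, put $\Psi_d=(0,b_0,0,d)$, and let $\chi_0$ be the restriction of $\Psi_0$ to $A$. Modulo $\ker\chi_0$, the groups $U_\beta$ and $U_{\alpha+\beta}$ generate a Heisenberg group. So for every smooth $G$-module $\sigma$,
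\[
\sigma_{A,\chi_0}=\cS(\cJ_F)\otimes\cR(\sigma).
\]
Here $\cR(\sigma)$ is a module for the root $\SL_2$ of $\alpha$, and $\cR(\sigma)_{U_\alpha,\psi_d}=\sigma_{N,\Psi_d}$.

\begin{lemma}\label{fiber}
There are a split quaternion algebra $C\subset\OO$, an element $b=b_0+J(x)$ with $x$ a basis of $C^0$, and a quadratic space $D\subset J((C^\perp)^3)$ with the following properties.
\begin{enumerate}
\item The points of $\Omega$ above $\Psi_d$ are the $\sG$-translates of the points $(0,b,c,d)$ with $c\in D$ of norm $d$.
\item The stabilizer of $b$ in $\sG\times\SO(b_0)$ is $\SO_4=C^1\cdot\SL_2'$. We can identify $D$ with $M_2(F)$ so that $C^1=\SL_2$ acts on the left, $\SL_2'$ acts on the right, and the norm is a multiple of $\det$.
\item $\cR(\Pi)=\ind_{C^1}^{\sG}\cS(D)$, with the Weil action on $\cS(D)$.
\item Let $c=J(c_1,c_2,c_3)\in D$ be nonzero. If $c$ is anisotropic, the $c_i$ span a nondegenerate hyperplane of $C^\perp$. If $c$ is isotropic, they span the null plane of the root subgroup fixing $c$, and the linear relation among them determines the $C^1$-orbit of $c$.
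\end{enumerate}
\end{lemma}

\begin{proof}
A point with $a=0$ has $b^\#=0$. We may take $b_0=\mathrm{diag}(b_1,b_2,b_3)$. For $b=b_0+J(x)$ the equation then says that $x_1\perp x_2$, $n(x_1)=b_2b_3$, $n(x_2)=b_1b_3$ and $b_3x_3=x_2x_1$. So $x$ is a basis of $C^0$ for a split quaternion algebra $C$, and the solutions form one $\sG$-orbit.

The points with a given $b$ form the orbit $\mathbf n(\cJ)(0,b,0,0)$. This is a copy of the ten-dimensional space $b\times\cJ$, with quadratic form $d$. On its Schwartz space $\cU_\beta$ acts by translations and $\cU_{\alpha+\beta}$ by characters, so $\SL_2$ acts by the Weil representation. The space is the orthogonal sum of $b\times\cJ_F=b\times\cJ_C$ and $D=b\times J((C^\perp)^3)$, of dimensions $6$ and $4$. This gives (1) and (3).

As an $\SO_4$-module, $(C^\perp)^3=F^2\otimes(F^2\otimes\Sym^2F^2)$. Hence $D=F^2\otimes K$, where $K\cong F^2$ is the kernel of multiplication into $\Sym^3F^2$. This gives (2). A nonzero vector of $K$ is a tensor of rank two, and the relation it defines is the square of that vector. This proves (4) for isotropic $c$. For anisotropic $c$, use that its stabilizer $\SO_3$ acts irreducibly on $F^3$.
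\end{proof}

Since $q(\Psi_d)=4d\det b_0$, the fiber of $\Omega$ above any $\Psi$ with $q(\Psi)\ne0$ is a $\sG$-torsor. For regular $\xi$ and $w=\Phi\otimes v\in\Theta[\pi]$, put
\[
F_w(\xi)=\int_{\sG}(g\Phi)(\xi)\,gv\,dg\in\pi .
\]
This identifies $\Theta[\pi]_{N,\xi_F}$ with $\pi$. In particular $\Theta(\tau)\ne0$. By (4), $\mathbf x$ is injective and its image is $v_\xi^\perp$ for an anisotropic $v_\xi\in V$, unique up to scalars. For the points in (1) we have $v_\xi\in C^\perp$.

\begin{corollary}\label{SU3}
For a submodule $W\subset\Theta[\pi]$, the space $W_\xi=\{F_w(\xi):w\in W\}$ is stable under the stabilizer of $v_\xi$ in $\sG$.
\end{corollary}

\begin{proof}
The stabilizer of $\xi_F$ in $\Sp_6$ has dimension $8$. Its action on the torsor gives a homomorphism to $\sG$ whose image preserves $W_\xi$ and the line $Fv_\xi$. The homomorphism is injective because $\mathbf x$ is. The stabilizer of $v_\xi$ is connected of dimension $8$, so it is the image.
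\end{proof}

\begin{lemma}\label{exp}
If $\tau$ is moderate, the exponents of $\Theta(\tau)$ along $\hh$ exceed $4$.
\end{lemma}

\begin{proof}
The quotient $\Pi_{\cN}$ of $\Pi_N$ contributes $6$ and $10$. The kernel is the Schwartz space of the points with $\xi_F=0$, on which $\hh(t)$ acts by $f\mapsto|t|^{10}f(t\,\cdot\,)$.

For such a point, $b^\#=0$ and $\Sp_6$-invariance show that $\mathbf x(w)\mathbf x(w')=0$ whenever $\langle w,w'\rangle=0$. So $\mathbf x(w)\mathbf x(w')=\langle w,w'\rangle z$ for some $z\in\OO$. The image of $\mathbf x$ is totally isotropic, so $\mathbf x$ has a kernel and $z=0$. Thus the image is a null plane or a null line.

The two strata give modules induced from $\sP$ and $\sQ$. Their radicals act trivially on the fibers, while $\aaa(t)$ and $\bb(t)$ act by scaling. After taking coinvariants against $\ttau$, the exponents are therefore $10-6+e$ and $(20-10+e')/2$. Here $e$ and $e'$ are exponents of $\ttau$ along $\aaa$ and $\bb$.
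\end{proof}

\subsection{The Fourier--Jacobi functor}
Let $P'=M'N'$ be the Heisenberg parabolic with center $Z'=U_{\alpha+3\beta}$. Let $\chi_1$ be the character $(a,b)=(1,0)$ of $A$. Since $A/Z'$ is Lagrangian in $N'/Z'$,
\[
\sigma_{Z',\psi}=\mathcal H\otimes\FJ(\sigma),\qquad \FJ(\sigma)=\sigma_{A,\chi_1},
\]
where $\mathcal H$ is the Heisenberg representation of $N'$. The space $\FJ(\sigma)$ carries a genuine action of $\Mp_6$, and also an action of $U_\alpha$. The Siegel radical $U_{\alpha+\beta}$ commutes with $U_\alpha$, and their joint stalks are the spaces $\sigma_{N,(1,0,c,d)}$. The module $\sigma$ is thin if and only if these vanish for $q=d^2+4\det c\ne0$.

For $x\in V^3$ put $\xi(x)=(1,J(x),J(x)^\#,\det J(x))$. Evaluation at these points identifies $\FJ(\Pi)$ with $\cS(V^3)$. The group $U_\alpha$ acts by $\psi(t\tr(x_1x_2x_3))$, and $\Mp_6$ acts by the Schr\"odinger model of the Weil representation. This is \cite[Propositions 3.4 and 4.3]{KS}, whose proofs do not depend on $\dim C$. We write $F_w(x)$ for $F_w(\xi(x))$; it depends only on the image of $w$ in $\FJ$.

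Suppose that $x_1,x_2$ generate a quaternion algebra $C$, and let $y$ be the projection of $x_3$ to $C^\perp$. Then $\xi(x)$ is regular if and only if $n(y)\ne0$. In that case $v_{\xi(x)}=ky$, where $k=x_1x_2-x_2x_1$.

\begin{lemma}\label{Gamma}
Any subspace $L\subset\FJ(\sigma)$ stable under $\Mp_6$ and $U_\alpha$ equals $\FJ(W)$ for a $G$-submodule $W\subset\sigma$.
\end{lemma}

\begin{proof}
Let $W$ be the set of $w$ such that $pw$ maps into $L$ for all $p\in P_2$. It is $P_2$-stable. As $U_\alpha(P_2\cap P')$ is dense in $P_2$ and $w$ is smooth, it suffices to test $p\in P_2\cap P'$.

Write $P'=(\Sp_6N')\rtimes T$ with a one-dimensional torus $T\subset P_2$. The condition then says that $tw$ maps into $\mathcal H\otimes L$ for all $t\in T$. So $W$ is also $P'$-stable, and $P_2$ and $P'$ generate $G$. Finally $W$ contains the subspace $\ind_{\Sp_6N'}^{P'}(\mathcal H\otimes L)$ of $\sigma(Z')$, so $\FJ(W)=L$.
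\end{proof}

\section{Jacquet Modules II}\label{JMII}

Let $Z_1\subset\Sp_6\subset M$ be a long root subgroup. The sum of the coroots of $Z$ and $Z_1$ defines maximal parabolics $Q\subset G$ and $\mathcal Q\subset\mathcal G$, of types $B_3$ and $D_7$, with radicals $U\subset\cU$. The center $U_7$ of $U$ has dimension $7$, and $S=U/U_7$ is the spin module of $\Spin_7$. The center of $\cU$ is the quadratic space $\cZ=U_7\oplus V$. It is generated by $Z$, $Z_1$ and $[Z_1,\cN]$. The quotient $\cU/\cZ=S\otimes\OO$ is a half-spin module, and contains $S$ as $S\otimes1$.

A character of $U$ is \emph{generic} if it corresponds to an anisotropic vector $s_0\in S$. The generic characters form one $Q$-orbit. Fix one, $\psi_U$. Its stabilizer in the Levi subgroup is a second copy $\sG'$ of $\sG$, under which $S=Fs_0\oplus V'$ with $V'\cong V$.

\subsection{A filtration}

\begin{proposition}\label{Jfilt}
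There is an exact sequence of $\sG\times\sG'$-modules
\[
0\to\ind_{\sQ^1}^{\sG}\cS(S)\to\Pi_{U,\psi_U}\to\cS(\sG)\to0 .
\]
The last term is $(\Pi_{\cZ})_{U,\psi_U}$ and is the regular representation. Here $\cS(S)$ is the restriction to $\{s_0\}\times S$ of the Weil representation $\cS(S\times S)$ of $\mathrm O(S)\times\Sp_4$, and $\sQ^1$ acts through a surjection onto the Jacobi subgroup of $\Sp_4$.
\end{proposition}

\begin{proof}
Let $v\ne0$ be a character of $\cZ$. After conjugation it is nontrivial on $Z$ and trivial on a complement to $Z$ in $\cZ\cap\cN$. This complement is an isotropic subspace of $\cN/Z$. The coinvariants of the Heisenberg representation $\Pi_{Z,\psi}$ under it are irreducible under $\cU\cap\cN$, and $\cU\cap\mathcal M\supset Z_1$ acts trivially on them. So $\Pi_{\cZ,v}=0$ unless $v$ is isotropic, and then it is the Heisenberg representation of $\cU$ attached to $v$.

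Hence $\Pi(\cZ)_{U_7}$ lives on the nonzero isotropic $v\in V$, which form the orbit $\sG/\sQ^1$. The commutator form attached to $v$ is $(s,s')(x,vx')$ on $S\otimes\OO$, so the symplectic space is $S\otimes(\OO/v\OO)$. The perfect group $\sG'\times\sQ^1$ must act by the Weil representation, and $\sQ^1$ maps onto the stabilizer of the vector $1$ in $\Sp(\OO/v\OO)$. Taking $(S\otimes1,\psi_U)$-coinvariants gives the first term.

Next consider $\Pi_{\cZ}$. By minimality and \cite{MW87,V14}, its stalk at a nonzero character of $\cU$ has dimension one if that character is a pure spinor, and is zero otherwise. A pure spinor is killed by a maximal isotropic subspace of $U_7\oplus V$. If this subspace meets $U_7$, the spinor has isotropic image when viewed in $\Hom(\OO,S)$. Otherwise the subspace is a graph, and the spinor is an isomorphism of spin modules. So the pure spinors sending $1$ to $s_0$ form a torsor under $\sG$, and also under $\sG'$. This torsor has rational points because $H^1(F,G_2)=1$.
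\end{proof}

Taking coinvariants against $\ttau$, we obtain an exact sequence of $\sG'$-modules
\begin{equation}\label{ell}
\mathcal K(\tau)\to\Theta(\tau)_{U,\psi_U}\xrightarrow{\ \ell\ }\ttau\to0,\qquad
\mathcal K(\tau)=(\cS(S)\otimes\ttau)_{\sQ^1}.
\end{equation}
Since $\cS(S)=\cS(Fs_0)\otimes\cS(V')$, every irreducible subquotient of $\mathcal K(\tau)$ is of RS type.

\subsection{Detecting submodules}

\begin{proposition}\label{key}
Let $\tau$ be moderate and let $W\subset\Theta(\tau)$ be a submodule with $\ell(W)=0$. Then $W$ is thin.
\end{proposition}

\begin{proof}
We use the notation of Lemma \ref{fiber}. Take $\sZ$ to be the upper unipotent subgroup of $C^1=\SL_2$, so that $\aaa(t)=\mathrm{diag}(t,t^{-1})$. Let $\mu\ne0$ be a functional on $\ttau$ transforming under $\sN$ by a character $\chi\ne1$. Such a $\mu$ exists. Indeed, any other long root subgroup of $\sN$ has a nonzero twisted Jacquet module, which is a multiple of a Heisenberg representation and so has nonzero $\sZ$-coinvariants.

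For $|t|\le1$, an Iwahori factorization shows that $\mu(\aaa(t)v)$ is a matrix coefficient. Thus
\begin{equation}\label{mu}
\mu(\aaa(t)v)=O(|t|^\varepsilon)\ \text{ for }|t|\le1,\qquad \mu(\aaa(t)v)=0\ \text{ for large }|t|.
\end{equation}
Write elements of $D$ as pairs of rows $(y;y')$. For $y\ne0$ define a functional on $\cR(\Theta(\tau))=(\cS(D)\otimes\ttau)_{\SL_2}$ by
\[
E(y)(f\otimes v)=\int_{\sZ\backslash\SL_2}(gf)(y;0)\,\mu(gv)\,dg .
\]
The integrand has compact support, by \eqref{mu}.

\smallskip\noindent\emph{Step 1: $E(y)$ vanishes on $\cR(W)$ for $y$ outside finitely many lines.}
Let $c=(y;0)=J(c_1,c_2,c_3)$ and $\xi=(0,b,c,0)$. As a functional on $\Theta(\tau)$,
\[
E(y)(\Phi\otimes v)=\int_{\sZ\backslash\sG}(g\Phi)(\xi)\,\mu(gv)\,dg .
\]
After conjugating by $\GL_3$ we have $c_3=0$, by Lemma \ref{fiber}(4). Then $c\times E_{33}=0$, so $\bar{\mathbf n}(tE_{33})\xi=(tb_{33},b,c,0)$. This point has rank one, which forces $b_{33}=0$. Hence $Z_1=\bar{\mathbf n}(FE_{33})$ fixes $\xi$. Use this $Z_1$ to define $\mathcal Q$. Evaluation at $\xi$ is then $\cZ$-invariant, so $E(y)$ factors through $(\Pi_{\cZ}\otimes\ttau)_{\sG}$. By hypothesis, the image of $W$ in this $U$-module has zero stalk at every generic character.

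A further change of basis gives $(b_0)_{23}=0$ and $(b_0)_{13}\ne0$. Consider the root subgroup $Y\subset U$ formed by the elements $\bar{\mathbf n}(t(E_{23}+E_{32}))$. Such an element changes $\xi$ only by replacing $x_3$ with $x_3-tc_2$. The new point lies above $\Psi_0$ and has the same $c$. By Lemma \ref{fiber}(1) and (4), it equals $g_t\xi$ for some $g_t\in\sG$ fixing $c_1$ and $c_2$. So $g_t\in\sN$, and $t\mapsto g_t$ parametrizes a line in $\sN/\sZ$.

The functional $E(y)$ transforms under $Y$ by $\chi(g_t)^{-1}$. Moving $y$ by $\SL_2'$ moves the line inside the irreducible module $\sN/\sZ$. So this character is nontrivial for $y$ outside finitely many lines.

The quadratic form on the characters of $U$ is a sum of four products, each pairing a root space in $N$ with one in $M$. Among the four in $N$, the character $\Psi_0$ is nontrivial only on the one dual to $b_{13}$. Its partner is $Y$: in the usual coordinates of $\Sp_6$ the two have weights $\epsilon_2$ and $-\epsilon_2-\epsilon_3$, while $Z_1$ has weight $-2\epsilon_3$. So $E(y)$ transforms under $(U\cap N)Y$ by a character all of whose extensions to $U$ are generic. It therefore vanishes on $W$.

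\smallskip\noindent\emph{Step 2: $\mu$ vanishes on $W_\xi$ for $\xi=(0,b,c,d)$ with $d\ne0$.}
Put
\[
\hat f(\eta;y')=\int f(y;y')\,\psi(\det(y;\eta))\,dy .
\]
In this model the Weil action is linear on the pair $(\eta;y')$, and $\sZ$ acts by $\psi(z\det(y';\eta))$. Let $K$ be a maximal compact subgroup of $\SL_2$. For a nonzero dependent pair $(\eta;y')$, define
\[
\hat E(\eta;y')=\int_{\sZ\backslash\SL_2}\widehat{gf}(\eta;y')\mu(gv)\,dg
=\int_K\int_{F^\times}\widehat{kf}(t\eta;ty')\,\mu(\aaa(t)kv)\,d^\times t\,dk .
\]
This converges absolutely by \eqref{mu}. The same estimate justifies
\[
\hat E(\eta;0)=\int E(y)\,\psi(\det(y;\eta))\,dy .
\]
So $\hat E(\eta;0)$ vanishes on $\cR(W)$. As $\cR(W)$ is stable under the Weil action, every $\hat E(sy';y')$ vanishes on it.

Let $c=(y;y')$ have determinant $\delta\ne0$. Up to a constant, Fourier inversion gives
\[
\int_{\sZ}(gf)(zc)\,dz=\int_F\widehat{gf}(sy';y')\,\psi(-s\delta)\,ds .
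\]
The right side may be taken over one large ball, independent of $g=\aaa(t)k$. Indeed, for $|t|$ bounded below the integrand has bounded support, and for small $|t|$ the full and truncated integrals both vanish by oscillation. Thus $\mu(F_w(\xi))$ is an integral of $\hat E(sy';y')(w)$ over that ball, and is zero.

\smallskip\noindent\emph{Step 3.}
Consider a null plane that is not orthogonal to $v_\xi$, with Heisenberg group $\sN''$. Write $V$ as the sum of this plane, a space $C''^{\,0}$ and an opposite plane. The component of $v_\xi$ in the opposite plane is nonzero. Contraction with a nonzero vector maps $\Sym^3F^2$ onto $\Sym^2F^2$. So after conjugating $C''$ by $\sN''$ we have $v_\xi\in C''^\perp$. The stabilizer of $v_\xi$ is transitive on the split quaternion algebras orthogonal to $v_\xi$. Hence it conjugates the center of $\sN''$ into $C^1$.

Step 2 applies to every root subgroup of $C^1$ and every $\mu$. By Corollary \ref{SU3}, we get $\mu(gW_\xi)=0$ for all $g$ in a dense subset of $\sG$. By smoothness this holds for all $g$, and so $W_\xi=0$ because $\ttau$ is irreducible. Every $\Psi$ with $q(\Psi)\ne0$ is conjugate to some $\Psi_d$, so $W$ is thin.
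\end{proof}

\section{Lifting unitarizable representations from $G_2$ to $F_4$}\label{lift}

\subsection{No thin constituents}

\begin{proposition}\label{nothin}
If $\tau$ is moderate, no irreducible subquotient $\sigma$ of $\Theta(\tau)$ is thin.
\end{proposition}

\begin{proof}
Let $X_1,X_2,X_3\subset\Mp_6$ be the long root subgroups acting on $\cS(V^3)$ through $n(x_1),n(x_2),n(x_3)$. Let $\hh_3$ be the coroot of $X_3$. It is conjugate to $\hh$, so the matrix coefficients of $\sigma$ at $\hh_3(t)$ are $O(|t|^{4+\varepsilon})$ by Lemma \ref{exp}.

Let $X$ be one of $Z',X_1,X_2$. Suppose that two smooth modules over $X$, its coroot and $\hh_3$ are in nondegenerate invariant duality. For $c\ne0$ the integral $\int_X\langle xv,v'\rangle\bar\psi_c(x)\,dx$ stabilizes. Up to a constant it equals $\langle e_Ov,v'\rangle$. Here $O$ is the orbit of $c$ under any small open subgroup of the coroot torus, and $e_O$ is the spectral projector onto $O$. If $v$ has nonzero stalk at $c$, then $e_Ov\ne0$, and it pairs nontrivially with some $v'$. Subdividing $O$ and translating $v'$ by the torus, we see that the resulting pairing of twisted Jacquet modules is nondegenerate. As $\hh_3$ commutes with $X$ and its coroot, the new matrix coefficients along $\hh_3$ are among the old ones.

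Apply this to $Z'$, $X_1$ and $X_2$ in turn, each time splitting off a Heisenberg representation. These three representations have matrix coefficients at $\hh_3(t)$ of exact size $|t|^{5/2}$, $|t|^{1/2}$ and $|t|^{1/2}$. (The first value holds because $N'/Z'$ contains five copies of the standard representation of the root $\SL_2$ of $X_3$.) We obtain modules $L_0=\FJ(\sigma)$, $L_1$ and $L_2$ over $\Mp_6$, $\Sp_4$ and $\Mp_2$. Their coefficients are
\[
O(|t|^{3/2+\varepsilon}),\qquad O(|t|^{1+\varepsilon}),\qquad O(|t|^{1/2+\varepsilon}).
\]
At each stage the decay shows that the group acts nontrivially, so the next module is nonzero for some choice of $c$.

For $\Theta(\tau)$, the last module is the fiber over orthogonal anisotropic vectors $x_1,x_2$, with $x_3$ orthogonal to both. If $C$ is the algebra generated by $x_1$ and $x_2$, this fiber is
\[
\cS(Fx_1x_2)\otimes(\cS(C^\perp)\otimes\ttau)_{C^1}.
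\]
On the first factor $U_\alpha$ acts by characters, and a conjugate of it under $\Mp_2$ acts by translations. So the subquotient $L_2$ has the form $\cS(F)\otimes R$, where $R\ne0$ is an $\SL_2$-module.

If $\sigma$ is thin, then $R$ has no stalk at $n(y)\ne0$, so $\SL_2$ acts trivially on $R$. Then $L_2$ contains an even Weil representation. That representation has coefficients of exact size $|t|^{1/2}$, a contradiction.
\end{proof}

\begin{corollary}\label{detect}
If $\tau$ is moderate and $W\subset\Theta(\tau)$ is a nonzero submodule, then $\ell$ maps $W_{U,\psi_U}$ onto $\ttau$.
\end{corollary}

\begin{proof}
$W$ has an irreducible subquotient, so it is not thin. Apply Proposition \ref{key}.
\end{proof}

\subsection{An invariant pairing}
The representation $\Pi$ is self-dual and unitarizable. By Theorem \ref{MS}, its exponents along $\aaa$ are at least $6$. The cocharacter $\bb$ is the sum of $\frac32\aaa$ and a coweight of $E_7$ along which $\Pi_7$ has exponents $3$ and $6$ \cite[Theorem 5.1]{KS}. Since $\Pi$ is spherical, it follows that its exponents along $\bb$ are at least $12$. Comparing with $\delta_{\sP}$ and $\delta_{\sQ}$ in the Cartan decomposition, we see that
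\[
\langle\Phi\otimes v,\Phi'\otimes v'\rangle=\int_{\sG}\langle g\Phi,\Phi'\rangle\langle gv,v'\rangle\,dg
\]
converges absolutely for moderate $\tau$. It is a $G$-invariant pairing of $\Theta(\tau)$ with $\Theta(\ttau)$. For unitarizable $\tau$, the same formula gives a hermitian form on $\Theta(\tau)$.

\begin{lemma}\label{pair}
For moderate $\tau$ the pairing is nondegenerate. For unitarizable $\tau\ne1$ the hermitian form is nonnegative on $\Theta(\tau)(Z')$.
\end{lemma}

\begin{proof}
The space $\Pi(Z')$ is compactly induced from the Heisenberg representation $\Pi_{Z',\psi}$, so it is $\cS(F^\times\times F\times\cJ)$. By Schur's lemma, the invariant form on it is given by integration. The group $\sG$ acts only through $V^3\subset\cJ$. The space is closed under taking absolute values, so Fubini's theorem applies. On $\Theta(\tau)(Z')$ the form is therefore an integral, over $F^\times\times F\times\cJ_F$, of expressions
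\[
\int_{\sG\backslash V^3}\langle F(x),F'(x)\rangle\,dx .
\]
Here $F$ and $F'$ are the functions attached to translates of the two vectors, and $x$ runs over the regular points. This gives nonnegativity. Also $F'$ can be any locally constant equivariant function that is compactly supported modulo $\sG$ in the regular set. So the radical is thin, hence zero by Proposition \ref{nothin}.
\end{proof}

\begin{theorem}\label{unitary}
Let $\tau\ne1$ be unitarizable, and suppose that $k=\dim\Hom_{\sG'}(\mathcal K(\tau),\ttau)$ is finite. Then $\Theta(\tau)$ is unitarizable of finite length, and $\dim\End_G\Theta(\tau)\le1+k$. In particular, $\Theta(\tau)$ is irreducible if $\tau$ is not of RS type.
\end{theorem}

\begin{proof}
Apply Corollary \ref{detect} to the image of an endomorphism $T$. It shows that $T\mapsto\ell\circ T$ is injective, and \eqref{ell} gives the bound. So the Bernstein center acts through a finite-dimensional algebra, and finitely generated submodules have finite length.

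By Lemma \ref{exp}, $\langle zw,w\rangle\to0$ as $z\to\infty$ in $Z'$. Let $w_j\in\Theta(\tau)(Z')$ be $w$ minus its average over the $j$-th of an exhausting sequence of compact subgroups of $Z'$. Then $\langle w_j,w_j\rangle\to\langle w,w\rangle$. By Lemma \ref{pair} the form is nonnegative and nondegenerate, hence positive definite. Thus $\Theta(\tau)$ is semisimple, and its length is at most $1+k$.
\end{proof}

\section{Representations of RS type}\label{RS}

\subsection{The Rallis--Schiffmann correspondence}
The minimal representation of $\SO(\OO)$ is $\Pi_4=\cS(\OO)_{\SL_2}$, and it is unitarizable. It carries an action of $S_3$ which realizes triality on $\Spin_8$ and commutes with $\sG$. By \cite{HMS98},
\[
\Pi_4=\bigoplus_{\eta\in\mathrm{Irr}(S_3)}\pi_\eta\otimes\eta,
\]
with each $\pi_\eta$ irreducible. Since $\cS(\OO)=\cS(V)\otimes\cS(F)$, the restriction of $\Pi_4$ to $\SO(V)$ is the sum of the theta lifts of an even and an odd Weil representation $\omega^\pm$ of $\Mp_2$. The two summands are the eigenspaces of a transposition.

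\begin{lemma}\label{list}
A representation of RS type is either the restriction of an irreducible $\SO(V)$-subquotient of $\cS(V)$, or one of the three representations $\pi_\eta$.
\end{lemma}

\begin{proof}
Split $\cS(V)$ into its supercuspidal and principal series parts under $\Mp_2$. By Gan and Gurevich \cite{GG06}, the theta lift to $\SO(V)$ of a supercuspidal $\rho\not\cong\omega^-$ remains irreducible on $\sG$. The lift of $\omega^-$ lies in $\Pi_4$.

The principal series part embeds in the module induced from its Jacquet module, which is the Schwartz space of the isotropic cone. So its irreducible $\sG$-subquotients are constituents of the representations $i_{\sQ}(\chi\circ\det)$. These are restrictions of the degenerate principal series of $\SO(V)$ on the cone.

By Mui\'c \cite{M97} (see \cite[Proposition 3.2]{GS23}), $i_{\sQ}(\chi\circ\det)$ is irreducible unless $\chi=\nu^{\pm5/2}$, or $\chi=\chi_0\nu^{\pm1/2}$ with $\chi_0^2=1$. It has length $3$ for $\chi=\nu^{\pm1/2}$ and length $2$ at the other points. At all these points the $\SO(V)$-module is reducible too: it has a proper constituent which is trivial, or the lift of an even Weil representation. For $\chi=\nu^{\pm1/2}$ this is the lift of $\omega^+$, which accounts for two of the three constituents.
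\end{proof}

\subsection{An upper bound}
Let $N_1\subset\Mp_2$ be the unipotent subgroup. Induction from $N_1$ will mean genuine induction.

\begin{lemma}\label{coef}
For a nonzero cubic form $\chi$,
\[
\cS(V)_{\sN,\chi}\cong\bigoplus_u\ind_{N_1}^{\Mp_2}\psi_{a(u)} .
\]
The sum is over the distinct rational linear factors $u$ of $\chi$, and $-a(u)$ is the discriminant of $\chi/u$ up to squares. Moreover $\cS(V)$ has no Whittaker functional for $\sG$.
\end{lemma}

\begin{proof}
In the mixed model for the null plane, $\cS(V)=\cS(F^2\otimes F^2)\otimes\cS(C^0)$ with $C^0=\Sym^2F^2$. The group $\Mp_2$ acts linearly on the first copy of $F^2$, and $\sZ$ acts by $\psi(z\det)$. So the $\sZ$-coinvariants live on the tensors $w\otimes u$. At the zero tensor $\sN$ acts trivially. If $w$ is fixed by $N_1$, then at the point $(w\otimes u,v)$ the group $\sN$ acts by the cubic form $uv$, and $N_1$ acts by $\psi_{n(v)}$. This gives the formula. For $\chi=u^3$, the remaining simple root group of $\sG$ fixes $u$ and $v=u^2$, so it acts trivially.
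\end{proof}

Let $\tau\ne1$ be of RS type. It is not generic. So by \cite[Section 3]{GS23} there is a separable $\chi$ with $0<\dim\ttau_{\sN,\chi}<\infty$. The number $m(\chi)$ of rational linear factors of $\chi$ is $1$ or $3$, by Lemma \ref{coef}.

\begin{proposition}\label{bound}
In this situation $\dim\Hom_{\sG'}(\mathcal K(\tau),\ttau)\le m(\chi)$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{coef} to the action of $\sG'$ on the factor $\cS(V')$ in $\mathcal K(\tau)$. The summand indexed by $u$ contributes the coinvariants of $\cS(Fs_0)\otimes\psi_{a(u)}\otimes\ttau$ under $N_1\sU$.

The $N_1\sU$-module $\cS(Fs_0)\otimes\psi_{a(u)}$ is induced from a character of $\sN$. This character is given by the Gram matrix of an orthogonal pair $(s_0,v)$ with norms in the ratio $1:a(u)$. Its cubic form is a linear form times a quadratic form of discriminant $-a(u)$, so it is conjugate to $\chi$. Hence the $\chi$-coefficient of $\mathcal K(\tau)$ has dimension $m(\chi)\dim\ttau_{\sN,\chi}$. Finally, $k$ independent maps to $\ttau$ give a surjection onto $\ttau^{\oplus k}$.
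\end{proof}

\subsection{An involution}
Let $C$ be a quaternion algebra, and let $s_y$ be the reflection of $C$ in an anisotropic vector $y$. Two copies of $\SL_2$ act on $\cS(C\times C)$ by the Weil representation, one in each variable. For $y\in C^\times$ put
\[
I_f(y,y')=\int_{C^1}f(gy,gy')\,dg,\qquad (\iota I)(y,y')=I(y,s_yy').
\]

\begin{lemma}\label{iota}
The operator $\iota$ preserves the space of functions $I_f$ and commutes with both Weil actions.
\end{lemma}

\begin{proof}
The $C^1$-orbit of $(y,y')$ is determined by $n(y)$, $n(y')$ and $z=\bar yy'$. In these coordinates $\iota$ is the reflection $z\mapsto-\bar z$. So we also have $(\iota I)(y,y')=I(s_{y'}y,y')$ when $y'\in C^\times$. Both Weil actions extend unitarily to $L^2(C^1\backslash C^2)$, because $\|I_f\|^2=\int_{C^1}\langle gf,f\rangle\,dg$ and this integral converges. Each commutes with $\iota$, by one of the two formulas.

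Let $\cS_0$ be the space of $f$ such that $\iota I_f$ has the form $I_{f'}$. It is stable under both Weil actions. It contains all differences $gf-f$ with $g\in C^1$, and all $f$ supported where $n(y)\ne0$ or where $n(y')\ne0$. So both copies of $\SL_2$ act trivially on $\cS(C\times C)/\cS_0$. We must show that this quotient is zero.

If $C$ is a division algebra, a functional on the quotient is a multiple of evaluation at $0$. That is not invariant under the torus of $\SL_2$.

If $C$ is split, then $C\times C$ is the space of $2\times4$ matrices, and $\iota$ is a reflection in the Pl\"ucker coordinates. So $\iota$ normalizes the action of $\SL_4$, and $\cS_0$ is $\SL_4$-stable. The quotient is thus supported on matrices of rank at most one. The element $\mathrm{diag}(t,t,t^{-1},t^{-1})$ is a product of elements of the two Weil tori, so it acts trivially on the quotient. Hence so does $\SL_4$. The rank one orbit has no $\SL_2\times\SL_4$-invariant measure, and evaluation at $0$ is excluded as before.
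\end{proof}

For regular $x\in V^3$, let $r_x\in\SO(V)$ be the element which fixes $v_{\xi(x)}$ and is $-1$ on its orthogonal complement.

\begin{proposition}\label{plus}
Let $\pi$ be an $\SO(V)$-subquotient of a sum of copies of $\cS(V)$. Then
\[
L(\pi)=\{F\in\FJ(\Theta[\pi]): r_xF(x)=F(x)\text{ for all regular }x\}
\]
is stable under $U_\alpha$ and $\Mp_6$.
\end{proposition}

\begin{proof}
If $\pi\subset\pi_1$, then $L(\pi)$ is the preimage of $L(\pi_1)$. So we may assume that $\pi$ is a quotient. Stability under $U_\alpha$ and the Siegel parabolic is clear, since $r_x$ is unchanged by $\GL_3$. It remains to treat the copy of $\Mp_2$ acting on $x_3$.

By local constancy we may fix $x_1,x_2$ generating a quaternion algebra $C$. We then work in $\cS(C^0)\otimes(\cS(C^\perp)\otimes\pi)_{C^1}$, and the condition concerns only the second factor. On $V=C^0\oplus C^\perp$ we have $r_x=-\kappa s_y\kappa^{-1}$. Here $\kappa$ is the identity on $C^0$ and is $y\mapsto ky$ on $C^\perp$, so it commutes with $C^1$.

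Identify $C^\perp$ with $C$, and let $F\in(\cS(C^\perp)\otimes\pi)_{C^1}$. Lift $F$ to a function of $y$ and of a vector in $V$, and apply Lemma \ref{iota}. This gives an element $F'$ such that
\[
(hF')(y)=r_x\,(hF)(y)\qquad\text{for all }h\in\SL_2\text{ and all anisotropic }y.
\]
If $F$ satisfies the condition, then $F-F'$ vanishes at all anisotropic $y$. It is therefore fixed by a root subgroup, hence by $\SL_2$. So $hF-hF'$ also vanishes at those points, and $hF$ satisfies the condition.
\end{proof}

\begin{theorem}\label{reducible}
If $\tau\ne1$ is unitarizable and of RS type, then $\Theta(\tau)$ is reducible.
\end{theorem}

\begin{proof}
By Lemma \ref{Gamma}, it suffices to find a proper nonzero subspace of $\FJ(\Theta(\tau))$ stable under $U_\alpha$ and $\Mp_6$. Every locally constant equivariant function which is compactly supported modulo $\sG$ in the regular set comes from $\FJ(\Theta(\tau))$. We apply Lemma \ref{list} to $\ttau$.

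Suppose first that $\ttau$ is the restriction of $\pi$. As $\pi$ is irreducible and infinite-dimensional, $r_x$ is not a scalar on it. So $L(\pi)$ is nonzero and proper.

Now suppose that $\ttau=\pi_\eta$. The intersection of the $S_3$-translates of $L(\Pi_4)$ has the form $\bigoplus_\eta L_\eta\otimes\eta$, and each $L_\eta$ is stable. Take $x$ such that $v=v_{\xi(x)}$ can be scaled to have norm $1$; this is an open condition. Then $r_x$ is conjugation by $v$. By the Moufang identity $v(zz')v=(vz)(z'v)$, its triality conjugates are left and right multiplication by $v$. Modulo the center, these three elements and the identity form a Klein four-group normalized by $S_3$.

The projector $e_x$ onto the vectors fixed by this group commutes with $S_3$, so it acts on $\pi_\eta$. The values at $x$ of the elements of $L_\eta$ form the space $e_x\pi_\eta$. As $v\to\infty$, the Howe--Moore theorem gives $\langle e_xu,u\rangle\to\frac14\|u\|^2$ for all $u\in\pi_\eta$. So $e_x\ne0,1$ on $\pi_\eta$ for some $x$, and $L_\eta$ is nonzero and proper.
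\end{proof}

This completes the proof of Theorem \ref{B}. For Theorem \ref{C}, note that $\rho$ has a Whittaker functional for some $\psi_a$, and $-a$ is not a square. By Lemma \ref{coef} we may take $m(\chi)=1$ in Proposition \ref{bound}. Then $\Theta(\tau_\rho)$ is semisimple and reducible, and its endomorphism algebra has dimension at most $2$. So it has two inequivalent summands.

\section{Lifting arbitrary representations}\label{rest}

\subsection{Induced representations}
In this section $\alpha,\beta$ are the long and short simple roots of $\sG$. We apply Theorem \ref{MS} to the Heisenberg parabolic of $\mathcal G$ with center $\sZ$. Now $G=\Aut(\cJ)$ acts on the two copies of $\cJ$ in $\mathbb W$, and restriction to $\sN$ is $(a,b,c,d)\mapsto(a,\tr b,\tr c,d)$.

As in \cite{KS}, the parabolics $Q$ and $Q_2$ of $G$ stabilize a singular line and a singular plane of trace zero elements of $\cJ$. They act on these through the weight $\omega_4$ and through $\GL_2$. We use Bourbaki's coordinates, in which $\omega_4=e_1$.

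\begin{proposition}\label{induced}
Let $\pi$ be a representation of $\GL_2$ of finite length.
\begin{enumerate}
\item $\Theta[i_{\sP}\pi]$ has finite length. It is isomorphic to $i_{Q_2}\pi$ when $i_{\sP}\pi$ is a standard module.
\item Let $\pi$ be irreducible and tempered. There is an irreducible representation $E_\pi$ of the Levi subgroup of $Q$ such that
\[
\Theta[i_{\sQ}(\pi\nu^s)]\cong i_Q(E_\pi|\omega_4|^s)
\]
for $\mathrm{Re}\,s\ge0$, and for all $s$ if $\pi$ is supercuspidal. The representation $E_\pi$ has Langlands exponent $(0,1,1,0)$, and it determines $\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases the lift is obtained from the normalized Jacquet module of $\Pi$ by taking $\GL_2$-coinvariants against the inducing representation.

(1) The module $\Pi_{\sN}$ has three layers; compare \cite[Theorem 7.6]{MS97}. The lowest lives on the points $(0,b,c,0)$ with $b,c$ a basis of a singular plane, and it contributes $i_{Q_2}\pi$. The next lives on the orbit of a point $(0,0,c,0)$ and is induced from a Borel subgroup of $\GL_2$. It contributes a module induced from a finite-dimensional representation of $Q$. The top layer is $\Pi_{\cN}$, whose contribution has finite length by \cite[Theorem 1.1]{KS}.

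The coroot of $\alpha+3\beta$ fixes $(0,0,c,0)$ and acts there by $|t|^5$. On the top layer, $\aaa(t)$ acts by $|t|^6$ or $|t|^{10}$. After normalizing, every cuspidal support in the upper two layers takes the value $\nu^3$ or $\nu^7$ on a positive coroot outside the Levi subgroup. If $i_{\sP}\pi$ is standard, the support of $\widetilde\pi$ has real part at most $1/2$ on these coroots. So some element of the Bernstein center kills the upper layers and is invertible on $\widetilde\pi$. These layers then contribute nothing.

(2) Consider the submodule of $\Pi_{\sU}$ coming from the points $(0,b,c,d)$ with $b\ne0$. These $b$ are singular of trace zero, and form one $G$-orbit. As in Lemma \ref{fiber}, the fiber over $b$ is the Weil representation on the quadratic space $b\times\cJ$. The vector $b\times1=-b$ is isotropic in this space. Taking coinvariants for the root groups of $\beta$ and $\alpha+\beta$ in $\sG$ leaves $\cS(S)$, where $S$ is the spin module of $\Spin_7\subset Q$.

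The stabilizer of $b$ in $\GL_2\times Q$ is given by $\det g=\omega_4(q)$. So the submodule contributes $i_Q(E_\pi|\omega_4|^s)$, where $E_\pi=(\cS(S)\otimes\pi)_{\SL_2}$ as a $\Spin_7$-module. The pair of cocharacters $(\bb,2e_1)$ fixes $b$ and acts on $\cS(S)$ by $|t|^{16}$. This cancels the normalizing factors $|t|^5$ and $|t|^{11}$, so $E_\pi$ has unitary central character.

The quotient of $\Pi_{\sU}$ by this submodule is a sheaf on the characters of $\cU_\beta\cU_{\alpha+\beta}\cong F^2\otimes\cJ$. By minimality it is supported on pure tensors. So it is built from a module induced from a Borel subgroup of $\GL_2$ and a quotient of a Jacquet module of the spherical representation $\Pi$. Hence it has no supercuspidal part. Its Jacquet module is filtered by quotients of the pieces on $(0,0,c,0)$ and on $\Pi_{\cN}$ that appeared in (1). As in (1), it contributes nothing.

For generic imaginary $s$, the representation $i_{\sQ}(\pi\nu^s)$ is irreducible, tempered and generic. By Theorem \ref{unitary} its lift is irreducible, so $E_\pi$ is an irreducible representation of the Levi subgroup. By \eqref{ell} the lift determines $i_{\sQ}(\pi\nu^s)$ among representations not of RS type. Hence $E_\pi$ determines $\pi$.

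Finally, take the parabolic subgroup of $\Spin_7$ defined by $e_2+e_3$, which stabilizes an isotropic plane in $S$. The Jacquet module of $\cS(S)$ has the quotient $\cS(M_2(F))$. On it $e_2+e_3$ acts by $|t|^2$, which is $|t|^{-2}$ after normalizing. The module $(\cS(M_2(F))\otimes\pi)_{\SL_2}$ has a nonzero tempered quotient, because $\pi$ lifts to $\pi\boxtimes\pi$ on $\mathrm{GSO}_{2,2}$. Frobenius reciprocity now gives the Langlands exponent.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Nonvanishing was shown in Section \ref{JMI}. For supercuspidal $\tau$, finite length follows from Theorem \ref{B}. Otherwise $\ttau$ is a quotient of some $i_{\sP}\pi$, or of some $i_{\sQ}\pi$ with $\pi$ supercuspidal, and Proposition \ref{induced} applies. This proves (1). From now on $\tau$ and $\tau'$ are not of RS type.

\smallskip\noindent\emph{Moderate representations.}
By \eqref{ell}, $\tau$ occurs exactly once as a subquotient of $\Theta(\ttau)_{U,\psi_U}$. By Corollary \ref{detect}, $\Theta(\ttau)$ has an irreducible socle. Lemma \ref{pair} identifies $\Theta(\tau)$ with the contragredient of $\Theta(\ttau)$. So $\theta(\tau)$ is irreducible, and
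\begin{equation}\label{recover}
\tau\text{ is a quotient of }\big(\widetilde{\theta(\tau)}\big)_{U,\psi_U}.
\end{equation}

\smallskip\noindent\emph{The other representations.}
Now $\tau=\ttau$ is the Langlands quotient of a standard module $I$, whose exponent $\lambda$ satisfies $\langle\lambda,\aaa\rangle\ge3$. The lift $\Theta(\tau)$ is a quotient of $\Theta[I]$. It suffices to show that $\Theta[I]$ is a quotient of a standard module of $G$. There are three cases.

(a) $I=i_{\sQ}(\pi\nu^s)$ with $\pi$ tempered and $s\ge3$. By Proposition \ref{induced}, $\Theta[I]$ is a quotient of a module induced from a Levi subgroup $\GL_2\times\GL_2$, with exponent $(s,1,1,0)$. This exponent is strictly dominant for that Levi subgroup, because $s>2$.

(b) $I=i_{\sP}(\pi\nu^s)$ with $\pi$ square-integrable and $s\ge3/2$. Write the trivial representation of $\SL_3\subset Q_2$ as a quotient of a principal series. Then $i_{Q_2}(\pi\nu^s)$ is a quotient of a module induced from a Levi subgroup of type $A_1$. Its exponents on the coroots of the radical are $1$, $2$, $3s$, $s+j$ and $2s+j$, with $|j|\le2$.

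The only one that may fail to be positive is $s-2\ge-1/2$. It belongs to a simple root which generates a $\GL_3$ together with the Levi subgroup. For $s\le2$ the corresponding induced representation of $\GL_3$ is irreducible, as the segments are not linked. So the module is standard, after applying one invertible intertwining operator if $s<2$.

(c) $I=i_{\sP}(\chi_1\times\chi_2)$, where the characters have real parts $s_1\ge s_2>0$ and $s_1+s_2\ge3$. Then $\Theta[I]$ is a quotient of a principal series of $G$. Its character takes the following values on the positive coroots:
\[
\nu,\quad \nu^2,\quad \chi_1/\chi_2,\quad \chi_1^2\chi_2,\quad \chi_1\chi_2^2,\quad \chi_1\nu^j,\quad \chi_2\nu^j,\quad \chi_1\chi_2\nu^j\qquad(|j|\le2).
\]
If $\chi_2=\nu$, then $\tau$ is a quotient of some $i_{\sQ}(\chi\circ\det)$ and so is of RS type. Hence $\chi_2\ne\nu$, and none of the listed values is $\nu^{-1}$. Invertible rank one intertwining operators therefore move the character to dominant position. At most three positive coroots have real part zero. They span a Levi subgroup which is a product of general linear groups, so its unitary principal series are irreducible. The resulting module is standard.

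This proves (2). In all three cases $\theta(\tau)$ is self-dual, by the remark in Section \ref{notation}.

\smallskip\noindent\emph{Injectivity.}
Suppose that $\theta(\tau)\cong\theta(\tau')=\sigma$. Whether or not $\tau$ is moderate, we have seen that $\widetilde\sigma$ is a subquotient of $\Theta(\ttau)$. If $\tau'$ is moderate, \eqref{recover} makes $\tau'$ a subquotient of $\Theta(\ttau)_{U,\psi_U}$. Then \eqref{ell} gives $\tau'\cong\tau$. By symmetry we may now assume that neither is moderate.

In (a), (b) and (c), consider the values of the Langlands exponent of $\sigma$ on the $26$-dimensional representation of the dual group. They consist of $0,\pm1,\pm2$ and the values of $\lambda$ on the $7$-dimensional representation, each shifted by $1$, $0$ and $-1$. This multiset determines $\lambda$. So either both representations are in case (a) with the same $s$, or neither is in case (a).

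In case (a), uniqueness of Langlands data gives $E_\pi\cong E_{\pi'}$, and so $\pi\cong\pi'$. In cases (b) and (c), the Langlands data of $\tau$ and $\sigma$ live on products of general linear groups, so they have $L$-parameters. Let $\varphi$ be the parameter of $\tau$ in the $7$-dimensional representation. By construction, the parameter of $\sigma$ in the $26$-dimensional representation is
\[
\varphi\otimes(\nu\oplus1\oplus\nu^{-1})\ \oplus\ \bigoplus_{|j|\le2}\nu^j .
\]
Removing summands in decreasing order of exponent, we recover $\varphi$. Its part of positive exponent is the sum of the parameter of the inducing representation of $\GL_2$ and the determinant of that parameter. The determinant has the largest exponent. So $\varphi$ determines $I$, and $\tau\cong\tau'$. This proves (3). \qed

\end{document}
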